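\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\hM}{\widehat M}
\newcommand{\tA}{\widetilde A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\logit}{logit}
\DeclareMathOperator{\osc}{osc}

\title{Strong approximation for random regular graphs and digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
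For $d\le n/2$ we couple the uniform random $d$-regular digraph, or graph, with the Erd\H os--R\'enyi model of the same density so that the adjacency matrices, compressed to the complement of the constant vector, differ by at most $d^{1/4}(\log n)^{O(1)}$ in operator norm. The exponent $1/4$ is optimal. Edge discrepancies and nontrivial eigenvalues have scale $\sqrt d$, so the coupling transfers them with their leading constants once $d$ exceeds a power of $\log n$. More generally, we show that a random subgraph with prescribed degrees in an expanding host graph is close to the electrical projection of a model with independent edges. The proof rests on a second-order estimate for edge probabilities, obtained from stable polynomials.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be the adjacency matrix of a uniform random $d$-regular digraph or graph on $[n]$. In the \emph{digraph case} we allow loops and put $p=d/n$. In the \emph{graph case} we assume that $dn$ is even and put $p=d/(n-1)$. We suppose that $0<p<1$, and write $\tA$ for the adjacency matrix of the corresponding Erd\H os--R\'enyi model, whose edges appear independently with probability $p$. Set
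\[
\sigma^2=d(1-p),\qquad P=I-\tfrac1n\one\one^{\mathsf T}.
\]
Two basic measures of pseudo-randomness are functions of the matrix $PAP$.
\begin{enumerate}
\item \textbf{Edge discrepancies.} If $e(U,U')=\one_U^{\mathsf T}A\one_{U'}$ counts the edges from $U$ to $U'$, then
\[
e(U,U')-\tfrac dn|U||U'|=\one_U^{\mathsf T}PAP\one_{U'} .
\]
\item \textbf{The nontrivial spectrum.} The singular values of $A$ other than $d$, and in the graph case the eigenvalues, are those of $PAP$ on $\one^\perp$.
\end{enumerate}
The natural scale for $PAP$ is $\sigma$. We will show that $A$ and $\tA$ can be constructed together so that $PAP$ and $P\tA P$ agree up to an error of order roughly $\sqrt\sigma$.

\subsection{Background on discrepancy and the spectral gap}

Cook \cite{Cook} used exchangeable pairs to prove tail bounds for codegrees and edge counts in random regular digraphs, matching the Erd\H os--R\'enyi bounds up to constants in the exponent. He conjectured that $\|PAP\|=O(\sqrt d)$ for all $d$. Bounds of this order were established by Cook, Goldstein and Johnson \cite{CGJ} and by Tikhomirov and Youssef \cite{TY}. For graphs, the sharp constant $2$ predicted by Vu \cite{Vu} is now known as well. See Friedman \cite{Fri} for fixed degree, and Bauerschmidt, Huang, Knowles and Yau \cite{BHKY}, Sarid \cite{Sar} and He \cite{He} for growing degree. The extremal cuts were determined by Dembo, Montanari and Sen \cite{DMS} in the regime where $n\to\infty$ first and $d\to\infty$ afterwards. These works treat one kind of statistic at a time.

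\subsection{Comparison with independent edges}

The main general tool for passing between the two models is the sandwich proposed by Kim and Vu \cite{KV}. It traps a random regular graph between two Erd\H os--R\'enyi graphs of densities $(1\pm\eps)p$. After work of Dudek, Frieze, Ruci\'nski and \v Sileikis \cite{DFRS}, Gao, Isaev and McKay \cite{GIM} and others, it was proved for all $d\gg\log n$ by Behague, Il'kovi\v c and Montgomery \cite{BIM}. See \cite{KRRS} for biregular graphs.

A sandwich does not resolve the two statistics above. Its width $\eps d$ must exceed the fluctuations of the degrees, so the uncertainty it leaves in $e(U,U')$ for large sets is at least $n\sigma$. This is the order of the largest discrepancy. Likewise, the bound it gives on $\|A-\tA\|$ is at least of order $\sigma$. To do better one has to find cancellation among the edges where the two graphs disagree.

\subsection{Results}

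\begin{theorem}[Main theorem]\label{thm:main}
There are absolute constants $C,c>0$ such that the following hold in both the digraph and the graph case, for every $d$.
\begin{enumerate}
\item There is a coupling of $A$ and $\tA$ under which, with probability $1-O(n^{-10})$,
\[
\|P(A-\tA)P\|\le\sqrt\sigma\,(\log n)^C .
\]
\item Under every coupling, $\|P(A-\tA)P\|\ge c\sqrt\sigma$ with probability $1-o(1)$.
\end{enumerate}
\end{theorem}

\begin{remark}
On the event in part (1), \emph{every} pair $U,U'$ satisfies
\[
\Big|e(U,U')-\tfrac dn|U||U'|-\one_U^{\mathsf T}P\tA P\one_{U'}\Big|\le\sqrt{\sigma|U||U'|}\,(\log n)^C .
\]
Moreover, each singular value of $PAP$ is within $\sqrt\sigma(\log n)^C$ of the corresponding one of $P\tA P$. This gives another proof of the known estimate $\|PAP\|=(2+o(1))\sigma$ for graphs when $\sigma$ exceeds a power of $\log n$.
\end{remark}

As an example of transference, we find the asymptotic size of the largest discrepancy. Let $\mathsf G$ be an $n\times n$ matrix of independent standard Gaussians, and put
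\[
g_n=\E\max_{x,y\in\{\pm1\}^n}x^{\mathsf T}\mathsf Gy,\qquad
\mathsf P_*=\lim_{n\to\infty} n^{-3/2}\,\E\max_{x\in\{\pm1\}^n}\sum_{i<j}\mathsf G_{ij}x_ix_j\approx0.7632 .
\]
These are the ground state energies of the bipartite and the ordinary Sherrington--Kirkpatrick models (see \cite{DMS} for $\mathsf P_*$), and $g_n$ has order $n^{3/2}$.

\begin{corollary}\label{cor:cuts}
Suppose that $\sigma\ge(\log n)^{C}$ for a large absolute constant $C$. Then the following hold with probability $1-o(1)$.
\begin{enumerate}
\item In the digraph case,
\[
\max_{U,U'}\big|e(U,U')-p|U||U'|\big|=\big(\tfrac14+o(1)\big)\sqrt{p(1-p)}\,g_n .
\]
\item In the graph case, the maximum cut and, for even $n$, the minimum bisection are respectively
\[
\tfrac14nd+\big(\tfrac12\mathsf P_*+o(1)\big)n\sigma\qquad\text{and}\qquad\tfrac14nd-\big(\tfrac12\mathsf P_*+o(1)\big)n\sigma .
\]
\end{enumerate}
\end{corollary}

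\begin{proof}
Let $\mathcal X$ be either $\{\pm1\}^n$ or its subset of balanced vectors, those with $|\sum_ix_i|\le1$. Let $\Phi(Z)$ be $\max_{x,y\in\mathcal X}x^{\mathsf T}PZPy$ in the digraph case, and $\max_{x\in\mathcal X}\pm x^{\mathsf T}PZPx$, with a fixed sign, in the graph case. The maximum in (1) is $\frac14\Phi(A)$ for $\mathcal X=\{\pm1\}^n$. In the graph case the cut defined by $x$ has size
\[
\tfrac14\Big(nd-x^{\mathsf T}PAPx-\tfrac dn\big(\textstyle\sum_ix_i\big)^2\Big).
\]
So it suffices to evaluate $\Phi(A)$ up to $o(n\sigma)$ for both choices of $\mathcal X$.

By Theorem \ref{thm:main}, $\Phi(A)=\Phi(\tA-\E\tA)+o(n\sigma)$ with probability $1-o(1)$. The function $\Phi$ is a maximum of at most $4^n$ linear forms with bounded coefficients, so $\Phi(\tA-\E\tA)$ has variance $O(n\sigma^2)$ by the Efron--Stein inequality. To find its mean we use Lindeberg's method, as in \cite{Cha}. Replacing the maximum by $\beta^{-1}\log\sum\exp(\beta\,\cdot)$ costs $O(n/\beta)$ and gives a function with third partial derivatives $O(\beta^2)$. Replacing the entries one at a time by Gaussians of the same variance then costs $O(\beta^2n\sigma^2)$. With $\beta=\sigma^{-2/3}$ we get
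\[
\E\Phi(\tA-\E\tA)=\sqrt{p(1-p)}\,\E\Phi(\mathsf G)+o(n\sigma).
\]
In the graph case $\mathsf G$ now denotes a GOE matrix with off-diagonal variance $1$, whose diagonal contributes $O(n)$.

Since $P\mathsf GP$ is independent of $\mathsf G-P\mathsf GP$, Jensen's inequality bounds $\E\Phi(\mathsf G)$ by the expected maximum over $\{\pm1\}^n$ with $P$ omitted. That is $g_n$ or $(2\mathsf P_*+o(1))n^{3/2}$. Conversely, by sign symmetry the maximizers of the latter problem are uniformly distributed. They become balanced after changing $O(\sqrt n)$ coordinates on average, at an expected cost of $O(n^{5/4})$. So the bound is sharp up to $o(n^{3/2})$.
\end{proof}

\subsection{Extension to irregular degrees and general host graphs}

Let $G=(V,E)$ be a simple graph on $n$ vertices, and let $B\in\{0,1\}^{V\times E}$ be its incidence matrix. A subgraph $x\in\{0,1\}^E$ has degree vector $Bx$. Given $q\in(0,1)^E$, let $Y$ have independent coordinates $Y_e\sim\mathrm{Ber}(q_e)$. Assuming that some subgraph has degree vector $Bq$, let $X$ have the law of $Y$ conditioned on $BY=Bq$.

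This includes the uniform subgraph with degrees $b$ whenever $Bq=b$ has a solution in $(0,1)^E$. Indeed, the solution of maximum entropy satisfies $\logit q_{uv}=\theta_u+\theta_v$ for some $\theta\in\R^V$, and then $X$ is uniform; see \cite{BH}.

Write
\[
w_e=q_e(1-q_e),\qquad s_v=\sum_{e\ni v}w_e,\qquad S=\diag(s),\qquad\delta=\min_vs_v .
\]
For $x\in\R^E$ let $M(x)$ be the symmetric $V\times V$ matrix with entry $x_{uv}$ for $uv\in E$ and zeros elsewhere. Put $\hM(x)=S^{-1/2}M(x)S^{-1/2}$. Let $\Pi$ be the orthogonal projection of $\R^E$ onto $\ker B$ for the inner product $\sum_ex_ex'_e/w_e$. For bipartite $G$, the map $\Pi$ cancels the degree excesses of $x$ along the electrical flow with conductances $w$.

\begin{definition}
For $0<\gamma\le\frac12$, the pair $(G,q)$ is \emph{$\gamma$-admissible} if $G$ is connected, $q_e\le1-\gamma$ for all $e$, and every eigenvalue of $\hM(w)$ other than $\pm1$ lies in $[-1+\gamma,1-\gamma]$.
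\end{definition}

\begin{theorem}[General strong approximation]\label{thm:gen}
There is an absolute constant $C$ with the following property. Let $(G,q)$ be $\gamma$-admissible, put $L=\gamma^{-1}\log n$, and suppose that $\delta\ge L^C$. Then $X$ and $Y$ can be coupled so that, with probability at least $1-n^{-10}$,
\begin{equation}\label{eq:gen}
\big\|\hM\big(X-q-\Pi(Y-q)\big)\big\|\le L^C\delta^{-3/4}
\end{equation}
and $\sum_{e\ni v}|X_e-Y_e|\le L^Cs_v\delta^{-1/2}$ for every vertex $v$.
\end{theorem}

When the $s_v$ are comparable, the typical size of $\|\hM(Y-q)\|$ is $\delta^{-1/2}$. The vector $\Pi(Y-q)$ is a sum of independent terms, so the theorem makes the theory of such sums available for $X$.

\begin{corollary}\label{cor:spec}
In the setting of Theorem \ref{thm:gen}, let $g$ have independent coordinates $g_e\sim N(0,w_e)$. After increasing $C$, the following hold with probability $1-O(n^{-10})$.
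\begin{enumerate}
\item The spectra of $\hM(X)$ and $\hM(q+\Pi g)$ are within Hausdorff distance $L^C\delta^{-2/3}$.
\item $\|\hM(X-q)\|\le2\rho+L^C\delta^{-2/3}$, where $\rho^2=\max_v\sum_{uv\in E}w_{uv}/(s_us_v)\le1/\delta$.
\end{enumerate}
\end{corollary}

For example, let $G$ be any $D$-regular graph with spectral gap $\gamma$ in the above sense. If $k\le D/2$ exceeds a large power of $L$, then a uniform $k$-regular spanning subgraph $X$ of $G$ satisfies
\[
\Big\|M(X)-\frac kDM(\one)\Big\|\le(2+o(1))\sqrt{k(1-k/D)} .
\]

\begin{remark}[Irregular degree sequences]
Suppose that $G$ is complete or complete bipartite, and $q$ is the maximum entropy solution. Then no spectral assumption is needed: if $\max q_e\le1-\gamma$ and $\delta\ge4/\gamma$, then $(G,q)$ is $\gamma^2/2$-admissible. To see this, put $x_v=e^{\theta_v}$, so that $\gamma^2x_ux_v\le w_{uv}\le x_ux_v$. For $G=K_n$ and $u\ne v$ we have $x_ux_v\le1/\gamma$ and $x_u\sum_yx_y\ge\delta$, so $x_v\le\frac14\sum_yx_y$. Any two rows of the stochastic matrix $S^{-1}M(w)$ therefore overlap in mass at least $\gamma^2/2$, and Doeblin's bound applies. In the bipartite case, two rows on the same side overlap in mass at least $\gamma^2$.
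\end{remark}

\begin{remark}[Limitations]
We have not optimized the powers of $\log n$. Theorem \ref{thm:main} therefore gives an error $o(\sigma)$ only for $d$ and $n-d$ above a large power of $\log n$, whereas the sandwich holds for $d\gg\log n$. We do not know whether the spectral gap in Theorem \ref{thm:gen} can be weakened to a bound on effective resistances.
\end{remark}

The coupling exposes the edges in random order, in the spirit of \cite{DFRS,GIM}. What is new is its analysis. We show that the conditional edge probabilities deviate from $q$ by a vector in $\ker\Pi$, up to a relative error of about $1/\delta$. The rest of $X-Y$ is then a sparse matrix martingale. Precise edge probabilities have previously been found by enumeration, as in \cite{BH,IM,LW}. Like Liebenau and Wormald \cite{LW}, we study ratios of counts for neighboring degree sequences. We control these ratios through stable polynomials \cite{BBL,Wag}, which lets us work in a sparse host graph.

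Section \ref{sec:tools} collects some tools. The estimate for edge probabilities is proved for bipartite graphs in Section \ref{sec:bip} and for all graphs in Section \ref{sec:nonbip}. Section \ref{sec:coupling} constructs the coupling, and Section \ref{sec:rest} deduces Theorem \ref{thm:main} and Corollary \ref{cor:spec}.

\subsection{Notation}

We write $a\lesssim a'$, or $a=\widetilde O(a')$, if $|a|\le L^Ca'$ for an absolute constant $C$. Constant factors are absorbed, since $L\ge2$. The exponent in a hypothesis such as $\delta\ge L^C$ is always chosen large compared with the implicit exponents in the argument that uses it. In particular $n$ is large. An event is \emph{likely} if it fails with probability $O(n^{-90})$.

Products and quotients of vectors are taken entrywise. We write $\one_F$ for the indicator vector of a set $F$, and $s(U)=\sum_{v\in U}s_v$. A subscript $F$ on $Q$ or $R$ (defined below) refers to the subgraph $(V,F)$ with the same $q$. We often use that $q_e\le w_e/\gamma$, so that $(Bq)_v\lesssim s_v$.

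\section{The projection and concentration tools}\label{sec:tools}

Let $Q=B\diag(w)B^{\mathsf T}=S+M(w)$. For $h$ in the range of $B$, put $Rh=B^{\mathsf T}\psi$, where $\psi$ is any solution of $Q\psi=h$. Then
\begin{equation}\label{eq:Pi}
\Pi x=x-w\,R(Bx).
\end{equation}
The kernel of $\Pi$ consists of the vectors $wB^{\mathsf T}\psi$, which we call \emph{gradients}.

\begin{lemma}\label{lem:poisson}
Let $(G,q)$ be $\gamma$-admissible with $\delta\ge1$, and let $h$ be in the range of $B$. Then $Q\psi=h$ has a solution with $\|\psi\|_\infty\lesssim\|h/s\|_\infty$. In particular $\|Rh\|_\infty\lesssim\|h/s\|_\infty$.
\end{lemma}

\begin{proof}
The operator $T=\frac12(I-S^{-1}M(w))$ is a contraction on $\ell^\infty$, and $Q=2S(I-T)$. It is self-adjoint on $\ell^2(s)$, with spectrum in $[0,1-\gamma/2]$ on the orthogonal complement of $\ker Q$. This complement contains $h/s$. Since $s(V)/\delta\le n^2$,
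\[
\|T^k(h/s)\|_\infty\le\min\{1,\,n(1-\gamma/2)^k\}\,\|h/s\|_\infty .
\]
Now take $\psi=\frac12\sum_{k\ge0}T^k(h/s)$.
\end{proof}

Define $\|x\|_*=\|\hM(x)\|+\|Bx/s\|_\infty$. As $\hM(x)$ is similar to $S^{-1}M(x)$, we have
\begin{equation}\label{eq:rowsum}
\|x\|_*\le2\max_v\frac1{s_v}\sum_{e\ni v}|x_e| .
\end{equation}
Combining this with \eqref{eq:Pi} and Lemma \ref{lem:poisson} gives
\begin{equation}\label{eq:Pibound}
\|\hM(\Pi x)\|\lesssim\|x\|_* .
\end{equation}

We quote two probabilistic facts.

\smallskip\noindent\emph{Freedman's inequality} \cite{Tro}. Consider a martingale of real symmetric matrices of order at most $n$, started at $0$. Suppose that its increments have norm at most $r$ and its predictable quadratic variation has norm at most $v^2$. Then its final value has norm $O(v\sqrt{\log n}+r\log n)$ with probability at least $1-n^{-100}$. For independent increments this is Bernstein's inequality.

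\smallskip\noindent\emph{Decoupling} \cite{dlPM}. Let $\xi$ have independent coordinates and let $\xi'$ be an independent copy. For real $a_{ef}$, all $t>0$ and an absolute constant $C$,
\[
\pr\Big(\Big|\sum_{e\ne f}a_{ef}\xi_e\xi_f\Big|\ge t\Big)\le C\,\pr\Big(\Big|\sum_{e\ne f}a_{ef}\xi_e\xi'_f\Big|\ge t/C\Big).
\]

\section{Edge probabilities in bipartite graphs}\label{sec:bip}

The key estimate says that conditioning on the degrees changes the edge probabilities by a gradient, up to an error of second order.

\begin{proposition}[Linear response]\label{prop:lr}
There is an absolute constant $C_1$ with the following property. Let $(G,q)$ be $\gamma$-admissible with $\delta\ge L^{C_1}$. Let $b$ be the degree vector of a subgraph, and suppose that $\kappa:=\|(b-Bq)/s\|_\infty\le L^{-C_1}$. Then $\pi=\E[Y\mid BY=b]$ satisfies
\[
\pi_e=q_e+w_e\big(R(b-Bq)\big)_e+\widetilde O\big(w_e(\kappa^2+\delta^{-1})+n^{-30}\big)\qquad(e\in E).
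\]
\end{proposition}

In this section we prove it for bipartite $G$, where the term $n^{-30}$ is not needed. We orient all edges from one side to the other. Since auxiliary edges will be added, we work first with general networks.

\subsection{Ratios of probabilities}

A \emph{network} is a loopless directed multigraph on $V$ with independent variables $Y_e\sim\mathrm{Ber}(q_e)$, where $0<q_e<1$. We define $w$ and $s$ as before, and put
\[
\partial x=\sum_{e=(u,v)}x_e(\one_u-\one_v),\qquad f(b)=\pr(\partial Y=b).
\]
Up to a monomial factor, $\sum_bf(b)z^b$ equals $\prod_{e=(u,v)}(q_ez_u+(1-q_e)z_v)$. This polynomial is homogeneous and \emph{stable}: it does not vanish when all variables lie in the open upper half-plane.

Each of the following operations takes a stable polynomial to a stable polynomial or to zero: extracting the coefficient of $z_u^k$; replacing $\sum_jF_jz_u^j$ by $F_k+F_{k+1}z_u$; and setting a variable equal to $1$. Indeed, they are composed of differentiation, inversion, scaling and specialization \cite[Lemma 2.4]{Wag}. Call a vector $\chi=\one_u-\one_v$ with $u\ne v$ a \emph{step}. We obtain three consequences.

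\begin{itemize}
\item[(S1)] Fix a line $b+\mathbb Z\chi$ on which $f$ is not identically zero. Extract the corresponding coefficient in all variables except $z_u,z_v$, and set $z_v=1$. The resulting \emph{line polynomial} in $z_u$ has only real, nonpositive zeros. So $k\mapsto f(b+k\chi)$ is log-concave and has no internal zeros.

\item[(S2)] Suppose that two such lines with direction $\chi$ differ by one in a coordinate $y\notin\{u,v\}$, and agree in all coordinates outside $\{u,v,y\}$. Their line polynomials $F,F'$ form a stable polynomial $F+z_yF'$. By the Hermite--Biehler theorem, the zeros of $F$ and $F'$ weakly interlace.

\item[(S3)] For distinct $u,v,y$, the polynomial
\[
f(b+\one_v-\one_y)+f(b+\one_u-\one_y)z_u+f(b)z_y+f(b+\one_u-\one_v)z_uz_y
\]
is stable or zero. Hence $f(b+\one_u-\one_v)f(b+\one_v-\one_y)\le f(b)f(b+\one_u-\one_y)$.
\end{itemize}

If $f(b+\chi)$ and $f(b-\chi)$ are positive, there is a unique $\lambda>0$ for which the law on $\mathbb Z$ proportional to $\lambda^kf(b+k\chi)$ has mean zero. Let $\nu(b,\chi)$ be its variance. Otherwise set $\nu(b,\chi)=0$. Put $\nu_*(b)=\min_\chi\nu(b,\chi)$. When $\nu_*(b)>0$, define
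\[
D_b(u,v)=\log\frac{f(b)}{f(b+\one_u-\one_v)},\qquad\varphi(b,\chi)=\log\frac{f(b)^2}{f(b+\chi)f(b-\chi)} .
\]
Thus $\varphi(b,\one_u-\one_v)=D_b(u,v)+D_b(v,u)$.

\begin{lemma}\label{lem:nu}
There is an absolute constant $\nu_0\ge10$ such that, if $\nu_*(b)\ge\nu_0$, then for all steps $\chi,\chi'$:
\begin{enumerate}
\item $1/(2\nu(b,\chi))\le\varphi(b,\chi)\le2/\nu(b,\chi)$;
\item $|\nu(b+\chi,\chi)-\nu(b,\chi)|\le1$ and $\nu_*(b+\chi')\ge\nu_*(b)-5$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\nu=\nu(b,\chi)$ and let $(a_k)$ be the tilted law. By (S1) it is the law of a centered sum of independent Bernoulli variables. Its characteristic function therefore satisfies $|\hat a(t)|\le e^{-\nu(1-\cos t)}$, and $\hat a(t/\sqrt\nu)=e^{-t^2/2}+o(1)$ locally uniformly as $\nu\to\infty$. Fourier inversion and dominated convergence give
\[
a_0\sim(2\pi\nu)^{-1/2},\qquad2a_0-a_1-a_{-1}\sim a_0/\nu,\qquad a_1-a_{-1}=o(a_0/\sqrt\nu),
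\]
uniformly over such laws. Hence $e^{-\varphi}=a_1a_{-1}/a_0^2=1-(1+o(1))/\nu$.

(2) Let the line polynomial have zeros $-r_i\le0$. Under the tilt $\lambda$, the exponent of $z_u$ has mean and variance
\[
m=\sum_i\frac{\lambda}{\lambda+r_i},\qquad v=\sum_i\frac{\lambda r_i}{(\lambda+r_i)^2}=\lambda\frac{dm}{d\lambda}.
\]
Differentiating again shows that $|dv/dm|\le1$. Also $v\to0$ at both ends of the range of $m$. This proves the first claim, and likewise for $b-\chi$.

Next pass to an adjacent line as in (S2), keeping $\lambda$ fixed. As functions of $r_i$, the summands of $m$ and $v$ have total variation $1$ and $\frac12$, and vanish at infinity. By interlacing, $m$ changes by at most $1$ and $v$ by at most $\frac12$. If the base point moves by a step, its $u$-coordinate changes by at most $1$. Adjusting $\lambda$ to recenter the law therefore changes $v$ by at most a further $2$.

So $\nu(\cdot,\chi)$ decreases by at most $\frac52$ along a step that shares exactly one vertex with $\chi$, provided $f$ is positive at the new point. A step $\one_y-\one_{y'}$ disjoint from $\chi$ is the sum of two such steps, $\one_y-\one_v$ and $\one_v-\one_{y'}$. The intermediate and final points are each one step from $b$, so $f$ is positive at both. This proves the second claim.
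\end{proof}

\begin{lemma}\label{lem:potential}
Suppose that $\nu_*(b)\ge\nu_0$, and let $\pi=\E[Y\mid\partial Y=b]$. There is $\psi\in\R^V$ such that
\[
|D_b(u,v)-(\psi_u-\psi_v)|\le\frac2{\nu_*(b)},\qquad
|\logit\pi_e-\logit q_e-(\psi_u-\psi_v)|\le\frac2{\nu_*(b)}
\]
for all $u\ne v$ and all edges $e=(u,v)$, respectively.
\end{lemma}

\begin{proof}
By (S1) and (S3), $D_b$ satisfies the triangle inequality. Fix a vertex $o$ and put $\psi_u=D_b(u,o)$. Then $\psi_u-\psi_v$ lies in the interval $[-D_b(v,u),D_b(u,v)]$, whose length is at most $2/\nu_*(b)$ by Lemma \ref{lem:nu}. It remains to show that $\logit\pi_e-\logit q_e$ lies in the same interval.

Let $\chi=\one_u-\one_v$, and let $a_k$ be the value of $f(b+k\chi)$ for the network with $e$ deleted. Then $f(b+k\chi)=q_ea_{k-1}+(1-q_e)a_k$. Since $f(b\pm\chi)>0$, (S1) shows that $a_{-1},a_0>0$. We have $\logit\pi_e-\logit q_e=\log(a_{-1}/a_0)$, and log-concavity of $(a_k)$ gives
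\[
\frac{f(b-\chi)}{f(b)}\le\frac{a_{-1}}{a_0}\le\frac{f(b)}{f(b+\chi)} .\qedhere
\]
\end{proof}

Say that a network has \emph{expansion} $h\le1$ if, whenever $s(U)\le s(V)/2$, the edges between $U$ and its complement have total $w$-weight at least $hs(U)$. Write $\osc\psi=\max\psi-\min\psi$.

\begin{lemma}\label{lem:osc}
In Lemma \ref{lem:potential}, suppose also that the network has expansion $h$ and that $s(V)\le n^2\min_vs_v$. If
\[
\eps:=\|(b-\partial q)/s\|_\infty+1/\nu_*(b)\le h/32,
\]
then $\osc\psi=O(\eps h^{-2}\log n)$.
\end{lemma}

\begin{proof}
Write $\nu_*=\nu_*(b)$ and $y_0=32\eps/h$, so that $4/\nu_*\le y_0\le1$. If $x=\logit\pi_e-\logit q_e$, then $\pi_e-q_e$ has the sign of $x$ and modulus at least $\frac12w_e\min(|x|,1)$. Its modulus is at most $2w_e|x|$ when $|x|\le1$.

Let $U=\{\psi\ge\lambda\}$ be a level set with $s(U)\le s(V)/2$. Regard $\pi-q$ as a flow. Since $\partial\pi=b$, its net value out of $U$ is at most $\|(b-\partial q)/s\|_\infty s(U)$. By Lemma \ref{lem:potential}, each edge between $U$ and its complement carries an outward flow of at least $-4w_e/\nu_*$. It carries at least $w_ey_0/4$ if $\psi$ drops by $y_0$ or more along it. So the edges of the latter kind have total weight at most $16\eps s(U)/y_0=hs(U)/2$.

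The remaining edges of the cut have weight at least $hs(U)/2$. Therefore
\[
s(\{\psi\ge\lambda-y_0\})\ge(1+h/2)\,s(U).
\]
Starting from $\lambda=\max\psi$, after $O(h^{-1}\log n)$ iterations we reach a level set with more than half of the total weight. The same holds for $-\psi$, and the two resulting sets intersect.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lr} for bipartite graphs}

For the oriented graph $G$, the operators $\partial$ and $B$ differ only by a sign on one side. We change the signs of $b$ accordingly. The main task is a lower bound on $\nu_*(b)$, which we obtain by deforming the network.

Given an integer $N$ and $t\in(0,1]$, form a network $G_t$ by adding, for each edge $e$, $N$ parallel and $N$ antiparallel edges, each with probability $tw_e$. This leaves $\partial q$ unchanged and increases each $s_v$. The total weight joining the ends of $e$ is between $\frac34$ and $1$ times $(1+2Nt)w_e$. The spectral gap gives $G$ expansion $\gamma/2$, so $G_t$ has expansion $\gamma/4$. Hence there is $K\lesssim1$, with $K\ge\nu_0$ and independent of $N$ and $t$, such that Lemma \ref{lem:osc} gives $\osc\psi\le K\eps$ whenever $\eps\le1/K$.

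Put $\Lambda=\delta/(1000K)$. For large $C_1$ we have $\Lambda\ge1000K$ and $\kappa\le1/(1000K)$. We claim that in every $G_t$,
\begin{equation}\label{eq:boot}
\nu_*(b)\ge\Lambda\quad\Longrightarrow\quad\nu_*(b)\ge2\Lambda .
\end{equation}
Assume that $\nu_*(b)\ge\Lambda$. Fix a step $\chi=\one_u-\one_v$, and put $k=\lfloor\Lambda/10\rfloor$ and $b_j=b+j\chi$ for $0\le j\le k$. By Lemma \ref{lem:nu}, $\nu_*(b_j)\ge\Lambda/2$. So the quantity $\eps$ at $b_j$ is at most $\kappa+k/\delta+2/\Lambda\le4/(1000K)$. Lemmas \ref{lem:potential} and \ref{lem:osc} now give $|D_{b_j}(u,v)|\le8/1000$. Using Lemma \ref{lem:nu} once more,
\[
\frac{k}{2(\nu(b,\chi)+k)}\le\sum_{j=1}^k\varphi(b_j,\chi)=D_{b_k}(u,v)-D_{b_0}(u,v)\le\frac{16}{1000} .
\]
If $\nu(b,\chi)\le2\Lambda$, the left side exceeds $1/50$, a contradiction. This proves \eqref{eq:boot}.

Now take $t=1$ and let $N\to\infty$, with everything else fixed. Then $\partial Y$ is a fixed random vector plus a sum of $N$ independent copies of a centered one. The support of the latter contains $0$ and generates the lattice of integer vectors with sum zero, since $G$ is connected. By the local central limit theorem, $f(b+k\chi)/f(b)\to1$ for each fixed $k$.

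It follows that $\nu(b,\chi)\to\infty$. Otherwise, along a subsequence, Chebyshev's inequality would put mass at least $\frac34$ of the tilted law on a fixed interval. An adjacent interval of the same length, on the side where $\lambda^k$ is larger, would then have mass at least $\frac34-o(1)$, which is impossible.

Fix $N$ so that $\nu_*(b)\ge2\Lambda$ at $t=1$. The support of $f$ is the same for all $t\in(0,1]$, so $\nu_*(b)$ is continuous in $t$. By \eqref{eq:boot}, $\nu_*(b)\ge2\Lambda$ for all $t\in(0,1]$.

Apply Lemmas \ref{lem:potential} and \ref{lem:osc} to $G_t$, and let $t\to0$ along a subsequence. The conditional edge probabilities converge to those of $G$, because $b$ has positive probability there. After undoing the change of signs, we obtain $\psi$ with
\[
\|\psi\|_\infty\lesssim\kappa+\delta^{-1},\qquad\logit\pi_e-\logit q_e=(B^{\mathsf T}\psi)_e+\widetilde O(\delta^{-1}).
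\]
Taylor expansion gives $\pi-q=wB^{\mathsf T}\psi+r$ with $|r_e|\lesssim w_e(\kappa^2+\delta^{-1})$. Since $B\pi=b$,
\[
\pi-q-wR(b-Bq)=\Pi(\pi-q)=\Pi r .
\]
By \eqref{eq:Pi} and Lemma \ref{lem:poisson}, $\Pi r$ obeys the same entrywise bound as $r$. \qed

\section{Edge probabilities in general graphs}\label{sec:nonbip}

We now prove Proposition \ref{prop:lr} for non-bipartite $G$, by conditioning on the edges inside the two parts of a random bipartition. In this section $X$ has the law of $Y$ given $BY=b$, so that $\E X=\pi$ and $b_v\lesssim s_v$.

The first lemma uses the random pairing of edges familiar from the analysis of the switch chain \cite{KTV}.

\begin{lemma}\label{lem:star}
If $F$ is a set of edges at a vertex $v$, then for $t>0$,
\[
\pr\Big(\Big|\sum_{e\in F}(X_e-\pi_e)\Big|\ge t\Big)\le2e^{-t^2/(8b_v)} .
\]
\end{lemma}

\begin{proof}
Let $X'$ be an independent copy of $X$, and condition on $X+X'$. Color an edge red if it is only in $X$, and blue if it is only in $X'$. The coloring is uniform among those with equal red and blue degrees at every vertex.

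At each vertex other than $v$, match the red edges with the blue edges uniformly at random. The number of choices does not depend on the coloring. Condition also on the resulting uncolored pairings. They split the colored edges into closed trails avoiding $v$ and at most $b_v$ trails with both ends at $v$. The coloring is now uniform among those that alternate along each trail and are balanced at $v$.

A trail from $v$ to $v$ of even length has one end of each color, and its two colorings are equally likely, independently of the rest. A trail of odd length has both ends of the same color, and a uniformly random half of these trails have red ends. Match the red-ended ones with the blue-ended ones at random, and condition on the resulting unordered pairs. Then $\sum_{e\in F}(X_e-X'_e)$ is a sum of at most $b_v$ independent symmetric terms, each bounded by $2$. Its moment generating function is at most $e^{2\lambda^2b_v}$. By Jensen's inequality the same holds for $\sum_{e\in F}(X_e-\pi_e)$.
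\end{proof}

\begin{lemma}\label{lem:cut}
Let $\tau\in\{\pm1\}^V$ be uniform and let $H=\{uv\in E:\tau_u\ne\tau_v\}$. Fix $z\in\R^E$. It is likely that:
\begin{enumerate}
\item $\big|(B(z\one_H))_v-\frac12(Bz)_v\big|\lesssim\big(\sum_{e\ni v}z_e^2\big)^{1/2}$ for all $v$;
\item $B(w\one_H)=(\frac12+\widetilde O(\delta^{-1/2}))s$ entrywise, and $(H,q)$ is $\gamma/2$-admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $\tau_v$, the edges at $v$ lie in $H$ independently with probability $\frac12$. This gives (1), and taking $z=w$ gives the first part of (2).

Let $W=\hM(w)$ and $\Sigma=\diag(\tau)$. The matrix playing the role of $W$ for $H$ is $W-\Sigma W\Sigma$, up to an error of norm $\widetilde O(\delta^{-1/2})$. Write $W=aa^{\mathsf T}+W_0$, where $a$ is the unit eigenvector with eigenvalue $1$. Then $\|W_0\|\le1-\gamma$. The second largest eigenvalue of $W-\Sigma W\Sigma$ is at most $\|W_0+W_1\|$, where $W_1=-\Sigma W_0\Sigma$.

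The columns $W^v$ of $W$ satisfy $\|W^v\|^2\le1/\delta$. Bernstein's inequality for $W\Sigma W=\sum_v\tau_vW^v(W^v)^{\mathsf T}$ therefore shows that it is likely that
\[
\|W_0W_1\|\le\|W\Sigma W\|\lesssim\delta^{-1/2}.
\]
The matrix $W_0^2+W_1^2$ has the same norm as the block matrix $(W_iW_j)_{i,j\in\{0,1\}}$. Hence $\|W_0+W_1\|^2\le(1-\gamma)^2+3\|W_0W_1\|$. So the second eigenvalue for $H$ is at most $1-\gamma/2$. In particular $H$ is connected. Its spectrum is symmetric because it is bipartite, and (2) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lr}]
Put $y=\pi-q$ and $\eps=\kappa+\delta^{-1/2}$. We must show that $|(\Pi y)_e|\lesssim w_e\eps^2+n^{-30}$. Fix $e$, and choose a bipartition with $e\in H$ for which Lemma \ref{lem:cut} holds with both $z=y$ and $z=\Pi y$.

Let $\eta=B((X-q)\one_H)$. This vector is determined by the restriction of $X$ to $E\setminus H$. Given that restriction, $X$ on $H$ is distributed as $Y$ on $H$ conditioned to have degrees $B(q\one_H)+\eta$.

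We have $\sum_{f\ni v}y_f^2\le\sum_{f\ni v}(\pi_f+q_f)\lesssim s_v$ and $By=b-Bq$. So Lemma \ref{lem:cut}(1) gives $\|\E\eta/s\|_\infty\lesssim\eps$. By Lemma \ref{lem:star} it is likely that $\|\eta/s\|_\infty\lesssim\eps$. On this event the bipartite case of the proposition gives
\[
\E[X_e\mid X|_{E\setminus H}]=q_e+w_e(R_H\eta)_e+\widetilde O(w_e\eps^2).
\]
We always have $\|R_H\eta\|_\infty\lesssim1$, by Lemma \ref{lem:poisson}. Taking expectations,
\begin{equation}\label{eq:firstpass}
y_e=w_e\big(R_HB(y\one_H)\big)_e+\widetilde O(w_e\eps^2+n^{-30}).
\end{equation}
In particular $|y_e|\lesssim w_e\eps+n^{-30}$. Since $e$ was arbitrary, this holds for every edge. The same bound holds for $\Pi y=y-wR(b-Bq)$.

Now $y-\Pi y$ is a gradient, and every gradient $x$ satisfies $x_e=w_e(R_HB(x\one_H))_e$. So \eqref{eq:firstpass} remains true with $\Pi y$ in place of $y$. Since $B\Pi y=0$, Lemma \ref{lem:cut}(1) and the bound just proved give
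\[
\big|\big(B((\Pi y)\one_H)\big)_v\big|\lesssim\eps\sqrt{s_v}\le\eps^2s_v .
\]
Lemma \ref{lem:poisson} for $H$ completes the proof.
\end{proof}

\section{Construction of the coupling}\label{sec:coupling}

In this section we prove Theorem \ref{thm:gen}. Here $X$ is conditioned on $BX=Bq$. For $F\subset E$ define
\[
y^F=\big(\E[X\mid X|_{E\setminus F}]-q\big)\one_F .
\]
This is the bias of the edges of $F$ after all other edges have been revealed.

\subsection{A typical intermediate state}

\begin{lemma}\label{lem:state}
There is an absolute constant $C_2$ with the following property. Let $L^{C_2}/\delta\le\theta\le1$, and let $F$ contain each edge independently with probability $\theta$, independently of $X$. Then it is likely that, for all $v$:
\begin{enumerate}
\item $\sum_{e\ni v}|y^F_e|\lesssim s_v\sqrt{\theta/\delta}$;
\item $\|\hM(\Pi y^F)\|\lesssim1/\delta$;
\item $\sum_{e\in F,\,e\ni v}(X_e+q_e)\lesssim\theta s_v$.
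\end{enumerate}
\end{lemma}

\begin{proof}
Condition on $X$, and put $x=X-q$ and $\xi=\one_F-\theta$. Then $Bx=0$ and $\sum_{e\ni v}|x_e|\lesssim s_v$. Let $\eta=B(x\one_F)=B(x\xi)$. By Bernstein's inequality, it is likely that (3) holds and that, for all $v$,
\begin{equation}\label{eq:bern}
|\eta_v|\lesssim\sqrt{\theta s_v},\qquad|(B(w\xi))_v|\lesssim\sqrt{\theta s_v},\qquad\|\hM(w\xi)\|\lesssim\sqrt{\theta/\delta}.
\end{equation}
On this event $B(w\one_F)=(1+\widetilde O((\theta\delta)^{-1/2}))\theta s$. Also the matrix playing the role of $\hM(w)$ for $F$ is within $\widetilde O((\theta\delta)^{-1/2})$ of $\hM(w)$ in norm. For large $C_2$, the pair $(F,q)$ is therefore $\gamma/2$-admissible.

Proposition \ref{prop:lr} applies to $F$ and the degree vector $B(q\one_F)+\eta$, with $\kappa\lesssim(\theta\delta)^{-1/2}$. It gives
\begin{equation}\label{eq:yF}
y^F_e=w_e(R_F\eta)_e+\widetilde O\Big(\frac{w_e}{\theta\delta}+n^{-30}\Big)\qquad(e\in F).
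\end{equation}
As $\|R_F\eta\|_\infty\lesssim(\theta\delta)^{-1/2}$, this proves (1).

For (2) we must compare $y^F$ with a gradient of the whole graph. By Lemma \ref{lem:poisson} there is $\psi$ with $Q\psi=\eta/\theta$ and $\|\psi\|_\infty\lesssim(\theta\delta)^{-1/2}$. Put $z=w\xi\,B^{\mathsf T}\psi$. We claim that it is likely that
\begin{equation}\label{eq:z}
\|z\|_*\lesssim1/\delta .
\end{equation}

First, $\hM(z)=\diag(\psi)\hM(w\xi)+\hM(w\xi)\diag(\psi)$, which has norm $\widetilde O(1/\delta)$ by \eqref{eq:bern}. Next, write $a_{ef}=(RB\one_f)_e$, so that $|a_{ef}|\lesssim1/\delta$ by Lemma \ref{lem:poisson}. Then
\[
(Bz)_v=\frac1\theta\sum_{e\ni v}\sum_{f\in E}w_ea_{ef}x_f\,\xi_e\xi_f .
\]
The terms with $e=f$ contribute $\widetilde O((\theta\delta)^{-1}\sum_{e\ni v}w_e|\xi_e|)=\widetilde O(s_v/\delta)$. For the other terms, decoupling lets us replace $\xi_f$ by an independent copy $\xi'_f$. We may then restore the diagonal terms at the same cost. The sum becomes
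\[
\sum_{e\ni v}w_e\xi_eh_e,\qquad h=\theta^{-1}RB(x\xi').
\]
As above, it is likely that $\|h\|_\infty\lesssim(\theta\delta)^{-1/2}$. Given $\xi'$, Bernstein's inequality bounds the sum by $\widetilde O(\sqrt{\theta s_v}\,(\theta\delta)^{-1/2})$, which is $\widetilde O(s_v/\delta)$. This proves \eqref{eq:z}.

Finally, we have
\[
w\one_F\,B^{\mathsf T}\psi=\theta wB^{\mathsf T}\psi+z .
\]
Applying $B$ gives $Q_F\psi=\eta+Bz$, so that $R_F\eta=B^{\mathsf T}\psi-R_FBz$ on $F$. By \eqref{eq:z} and Lemma \ref{lem:poisson} for $F$, we have $\|R_FBz\|_\infty\lesssim1/(\theta\delta)$. Thus \eqref{eq:yF} becomes
\[
y^F=\theta wB^{\mathsf T}\psi+z+r,
\]
where $r$ is supported on $F$ and obeys the error bound in \eqref{eq:yF}. By \eqref{eq:rowsum}, $\|r\|_*\lesssim1/\delta$. The first term is a gradient, so (2) follows from \eqref{eq:Pibound}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gen}}

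Let $m=|E|$. Take a uniformly random ordering $e_1,\dots,e_m$ of $E$ and independent uniform variables $U_1,\dots,U_m\in[0,1]$. Put $F_k=\{e_k,\dots,e_m\}$ and $\theta_k=|F_k|/m$. For $k=1,\dots,m$ in turn, with $e=e_k$, set
\[
X_e=1\ \text{ if and only if }\ U_k\le q_e+y^{F_k}_e,\qquad\quad Y_e=1\ \text{ if and only if }\ U_k\le q_e .
\]
Here $y^{F_k}$ is evaluated at the values of $X$ already chosen. Given the ordering, $X$ and $Y$ have the required laws. So each of them is independent of the ordering.

Let $\E_{k-1}$ denote expectation conditional on $(e_j,U_j)_{j<k}$, and put $\Delta_k=(X_{e_k}-Y_{e_k})\one_{e_k}$. Then
\begin{equation}\label{eq:drift}
\E_{k-1}\Delta_k=\frac{y^{F_k}}{|F_k|},\qquad\E_{k-1}|\Delta_k|=\frac{|y^{F_k}|}{|F_k|},
\end{equation}
with absolute values taken entrywise.

Let $\ell$ be the last index with $\theta_\ell\ge L^{C_2}/\delta$, so that $\theta_\ell\lesssim1/\delta$. The set $F_k$ is distributed as the set $F$ in Lemma \ref{lem:state}, with $\theta=\theta_k$, conditioned on $|F|=\theta_km$. This event has probability at least $1/(m+1)$, since $\theta_km$ is the mode of $|F|$. Hence, with probability $1-O(n^{-80})$, the conclusions of Lemma \ref{lem:state} hold for $F_k$ for all $k\le\ell$.

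Let $I_k$ be the indicator that conclusion (1) holds for $F_k$. It is determined by the first $k-1$ steps. Consider the martingale sum
\[
Z=\sum_{k\le\ell}I_k\,(\Delta_k-\E_{k-1}\Delta_k).
\]
The increments of $\hM(Z)$ have norm at most $2/\delta$. For $e=uv$, the matrix $\hM(\one_e)^2$ is diagonal, with entries $1/(s_us_v)$ at $u$ and $v$. By \eqref{eq:drift}, the predictable quadratic variation of $\hM(Z)$ therefore has norm at most
\[
\sum_{k\le\ell}\frac{I_k}{|F_k|}\max_v\frac1{\delta s_v}\sum_{e\ni v}|y^{F_k}_e|
\lesssim\delta^{-3/2}\sum_{j=1}^m\frac{\sqrt{j/m}}j\le2\delta^{-3/2}.
\]
The same bounds hold for each of the scalar martingales $(BZ)_v/s_v$. By Freedman's inequality it is likely that
\begin{equation}\label{eq:Z}
\|Z\|_*\lesssim\delta^{-3/4}.
\end{equation}
Similarly, the number of disagreements at $v$ during steps $k\le\ell$ with $I_k=1$ has compensator $\widetilde O(s_v\delta^{-1/2})$. So it is likely to be $\widetilde O(s_v\delta^{-1/2})$.

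The last steps contribute $r=\sum_{k>\ell}\Delta_k$. By conclusion (3) for $F_\ell$, and Bernstein's inequality for $Y$ given the ordering, with probability $1-O(n^{-80})$ we have
\[
\sum_{e\ni v}|r_e|\le\sum_{e\in F_\ell,\,e\ni v}(X_e+Y_e)\lesssim s_v/\delta\qquad\text{for all }v.
\]
This completes the bound on the number of disagreements. By \eqref{eq:rowsum} it also gives $\|r\|_*\lesssim1/\delta$.

On the intersection of the events above, all $I_k$ equal $1$, and so
\[
X-Y=Z+r+\sum_{k\le\ell}\frac{y^{F_k}}{|F_k|}.
\]
Apply $\Pi$, and note that $\Pi(X-Y)=X-q-\Pi(Y-q)$. By \eqref{eq:Pibound}, \eqref{eq:Z} and conclusion (2) of Lemma \ref{lem:state},
\[
\|\hM(\Pi(X-Y))\|\lesssim\delta^{-3/4}+\frac1\delta+\frac1\delta\sum_{j=1}^m\frac1j\lesssim\delta^{-3/4}.
\]
This is \eqref{eq:gen}. \qed

\section{Regular graphs and the spectrum}\label{sec:rest}

\begin{proof}[Proof of Theorem \ref{thm:main}]
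(1) Passing to complements, we may assume that $p\le\frac12$. Note that $\sigma^2\ge\frac12$. If $\sigma$ is at most a fixed power of $\log n$, it is likely that all degrees in both models are at most a power of $\log n$. Then any coupling works.

Otherwise apply Theorem \ref{thm:gen} with $q\equiv p$, taking $G=K_{n,n}$ in the digraph case and $G=K_n$ in the graph case. Both are $\frac12$-admissible, with $s_v=\delta=\sigma^2$. Hence
\[
\|M(\Pi(X-Y))\|\lesssim\sigma^2\sigma^{-3/2}=\sqrt\sigma .
\]
In the digraph case $\Pi$ acts on $n\times n$ matrices as $Z\mapsto PZP$, and we are done. In the graph case, \eqref{eq:Pi} gives
\[
M(\Pi(X-Y))=A-\tA-\phi\one^{\mathsf T}-\one\phi^{\mathsf T}+2\diag(\phi)
\]
for some $\phi\in\R^n$. We have $\|\phi\|_\infty\lesssim1$ by Lemma \ref{lem:poisson} and the bound on disagreements. Multiplying by $P$ on both sides proves the claim.

(2) Let $Z=A-\tA$. Its row sums are the differences between $d$ and the degrees of $\tA$, whatever the coupling. Each has variance $\sigma^2$ and expected modulus at least $c\sigma$. By the Efron--Stein inequality, the sum of their moduli has variance $O(n\sigma^2)$. Since the entries of $Z$ lie in $\{0,\pm1\}$, it follows that $\|Z\|_{\mathrm F}^2\ge cn\sigma/2$ with probability $1-o(1)$. On the other hand,
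\[
\E\|Z-PZP\|_{\mathrm F}^2\le\frac1n\,\E\big(\|Z\one\|^2+\|Z^{\mathsf T}\one\|^2\big)=2\sigma^2=o(n\sigma).
\]
Thus $\|PZP\|^2\ge\|PZP\|_{\mathrm F}^2/n\ge c\sigma/4$ with probability $1-o(1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spec}]
We use the universality theorem of Brailovskaya and van Handel \cite[Theorem 2.6]{BvH}. Let $\Xi$ be a deterministic symmetric $n\times n$ matrix plus a sum of independent centered symmetric matrices of norm at most $r$. Put
\[
v^2=\|\E(\Xi-\E\Xi)^2\|,\qquad v_*^2=\sup_{\|a\|=\|a'\|=1}\operatorname{Var}(a^{\mathsf T}\Xi a').
\]
Then, with probability at least $1-ne^{-t}$, the spectrum of $\Xi$ is within Hausdorff distance $O(v_*t^{1/2}+r^{1/3}v^{2/3}t^{2/3}+rt)$ of the spectrum of the Gaussian matrix with the same mean and covariance.

Apply this to
\[
\hM(\Pi(Y-q))=\sum_e(Y_e-q_e)\hM(\Pi\one_e),
\]
with and without the deterministic term $\hM(q)$. The Gaussian counterpart of this sum is $\hM(\Pi g)$. By \eqref{eq:Pibound}, $r\lesssim1/\delta$. Since $\Pi g$ and $g-\Pi g$ are independent, $v$ and $v_*$ are at most their values for $\hM(g)$. So $v\le\rho\le\delta^{-1/2}$ and $v_*\le1/\delta$. For $t=11\log n$ the distance is $\widetilde O(\delta^{-2/3})$. Together with \eqref{eq:gen}, this proves (1), and it reduces (2) to a bound on $\|\hM(\Pi g)\|$.

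A centered symmetric Gaussian matrix has expected norm at most $2v+O(v^{1/2}\omega^{1/2}\log^{3/4}n)$, where $\omega^2$ is the norm of the covariance matrix of its entries \cite[Corollary 2.2]{BBvH}. For $\hM(g)$ we have $v=\rho$ and $\omega\le1/\delta$. By Jensen's inequality,
\[
\E\|\hM(\Pi g)\|\le\E\|\hM(g)\|\le2\rho+\widetilde O(\delta^{-3/4}).
\]
Gaussian concentration, with $v_*\le1/\delta$, finishes the proof.
\end{proof}

\end{document}
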